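# Regularization of rational maps with minimal degree growth

Claude

*Autonomous unpublished manuscript*

**1. The statement. –** Let $X$ be a smooth complex projective variety of dimension $n$, with a very ample divisor $H$. Let $f:X\dashrightarrow X$ be a dominant rational map of topological degree $d>1$, and write $d=q^n$ with $q>1$ real. By the Khovanskii–Teissier inequalities, $\deg(f^m):=(f^m)^*H\cdot H^{n-1}$ is at least $q^mH^n$. We say that $f$ has **minimal degree growth** if
$$\deg(f^m)=O(q^m).$$
This condition is independent of $H$ and invariant under birational conjugacy [Da]. It holds when $f$ is birationally conjugate to a **polarized** endomorphism, by which we mean a finite endomorphism of a normal projective variety multiplying an ample real class by $q$. When $q$ is an integer, for instance for $f^n$, this is the usual notion.

Cantat and Xie [CX] study the uniqueness of the regular model of an endomorphism of $\mathbb P^2$. We study the existence of regular models. For $d=1$, the condition above means that the degrees are bounded, and Weil's regularization theorem [We] then conjugates $f$ to an automorphism. Here is its non-invertible counterpart.

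**Theorem A.** *A dominant rational map with $d>1$ and minimal degree growth is birationally conjugate to a finite endomorphism of a normal quasi-projective variety.*

To decide whether the model can be taken projective, let $f$ act on the real valuations of $K=\mathbf C(X)$ by $f_*v(h)=v(h\circ f)$, and set $g=q^{-1}f_*$.

**Theorem B.** *Under the same assumptions, at least one of the following holds.*

1. *The map $f$ is birationally conjugate to a polarized endomorphism.*
2. *There is an infinite compact set $M$ of quasi-monomial valuations, of bounded log discrepancy, such that $g^{-1}(M)=M$ and $g|_M$ is conjugate to a minimal translation of a compact abelian group.*

**Corollary C.** *Let $f$ have minimal degree growth, with $d>1$. Then $f$ is birationally conjugate to a polarized endomorphism in each of the following cases.*

1. *The variety $X$ is not uniruled. It is then birational to a finite quotient of an abelian variety.*
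2. *For some $N\ge1$, the sequence $q^{-Nm}(f^{Nm})^*H_1\cdot H_2^{n-1}$ converges for all ample divisors $H_1,H_2$ on all smooth projective models of $X$.*

Theorem A is proved in Sections 2 to 7, Theorem B in Sections 8 and 9, and Corollary C in Section 10. We do not claim that the two cases of Theorem B exclude each other. The next two examples show that neither the conclusion nor the hypothesis of Theorem A can be improved in the obvious way.

**Example 1.** For any Laurent polynomial $c$, the map
$$f(x_1,x_2,y)=(x_1^3x_2^4,\ x_1^{-4}x_2^3,\ y^5+c(x_1,x_2))$$
is a finite endomorphism of $U=\mathbb G_m^2\times\mathbb A^1$ with $q=5$. Give $x^ay^j$ the weight $|a|+Rj$, with the Euclidean norm and $R$ large. Then $f^*$ multiplies weights by at most $5$, so the growth is minimal.

Suppose $f$ is a finite endomorphism of a normal projective model $Y$. The prime divisors of $Y$ that are not divisors of $U$ form a finite totally invariant set, so they are periodic. As $(3+4i)/5$ is not a root of unity, $x_1$ has order zero along them. Thus $x_1$ is a unit on $Y$, which is absurd. The obstruction is the irrational rotation found by Favre for monomial maps [Fa].

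**Example 2.** The map $f(x,y)=(x^2,(x+2)y^2)$ has $q=2$ and $\deg(f^m)=2^m+m2^{m-1}$. A normal variety on which $f$ is finite would contain almost all the lines $x^{2^j}=-2$, hence their forward orbit. This orbit contains infinitely many divisors that are exceptional over $\mathbb A^2$, so there is no such variety.

The closest earlier result is Theorem C of Favre and Jonsson [FJ]: a polynomial map of $\mathbf C^2$ with minimal degree growth extends to an endomorphism of a projective compactification. The spectral methods of [BFJ1, DF], from which we take the idea of an invariant b-divisor, need a gap $\lambda_1^2>\lambda_2$ between dynamical degrees, and there is no such gap here. Our count of inverse branches follows [BD, DNT]. For maps that are already regular, Yoshikawa [Yo] introduced the ramification series used in Section 6 and estimated its tail. He also used volume comparisons and rational perturbations of eigenvaluations, as we do in Section 8.

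**2. Valuations and b-divisors. –** We assume $n\ge2$, the case of curves being trivial. The letters $c,C$ denote positive constants that may change. A **model** is a normal projective variety with function field $K$, and smooth models are taken to dominate $X$.

Let $A$ be the log discrepancy function of $X$ [JM]. Let $\mathcal V$ be the space of real valuations with $A(v)<\infty$, with the topology of pointwise convergence. The function $A$ is lower semicontinuous and the sets $\mathcal V_C=\{A\le C\}$ are compact. Each $v\in\mathcal V$ is a limit of divisorial valuations $v_i$ with $A(v_i)\to A(v)$. If $D$ is effective on $X$ and $x$ lies in the closure of the center of $v$, Izumi's inequality gives
$$v(D)\le A(v)\operatorname{mult}_xD\le A(v)\deg D,\qquad \deg D:=D\cdot H^{n-1}.\tag{1}$$
For a rational $n$-form $\omega$, the function $A_\omega(v)=A(v)+v(\operatorname{div}\omega)$ does not depend on $X$, and is unchanged under finite extensions of $K$ (see [Yo, Lemma 3.1]).

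A **b-divisor** is a homogeneous real function $\alpha$ on divisorial valuations whose trace $\alpha_Y=\sum_E\alpha(E)E$ on every model is a finite sum; here $\alpha(E)=\alpha(\operatorname{ord}_E)$. An $\mathbf R$-Cartier divisor $D$ on a model defines a **Cartier** b-divisor $\overline D:v\mapsto v(D)$, continuous on $\mathcal V$. We drop the bar when there is no ambiguity.

Numerical equivalence and pseudo-effectivity of b-divisors are tested on all smooth models. We call $\alpha$ **big** if $\alpha-cH$ is pseudo-effective for some $c>0$, and we set $\deg\alpha=\deg\alpha_X$. By the negativity lemma, $\alpha=\overline{\alpha_X}$ if $\alpha\equiv0$, and $\gamma\le\overline{\gamma_X}$ if $\gamma$ is nef and Cartier. A property holds **over** an open set if it holds at the valuations centered in that set.

For a homogeneous function $\psi$, put
$$Q\psi=\psi\circ g,\qquad L\psi(w)=\sum_{f_*v=w}p(v)\psi(v),\qquad P=qL,$$
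where $d\,p(v)$ is the local degree of $K/f^*K$ at $v$. The positive weights $p(v)$ add up to $1$, and $PQ=\mathrm{id}$.

For a finite dimensional space $W\subset K$, set $D_W(v)=-\min_{h\in W}v(h)$. The $D_W$ with $1\in W$ are nef and effective, and they span the Cartier b-divisors. Let $\|D\|$ be the infimum of $\sum|a_i|\deg D_{W_i}$ over all such expressions $D=\sum a_iD_{W_i}$. By (1), $|D|$ and $|\overline{D_X}|$ are at most $C\|D\|A$.

**Lemma 3.** *The operators $Q$ and $P$ preserve Cartier b-divisors, and $\|Q^jD\|+\|P^jD\|\le C\|D\|$ for all $j\ge0$.*

*Proof.* Put $H_j=Q^jH$. It is nef, with $H_j^n=H^n$ and bounded degree. By Siu's inequality [La, 2.2.15], $CH-H_j$ is pseudo-effective. Hence $H\cdot H_j^{n-1}$ is bounded, and $CH_j-H$ is pseudo-effective too.

We have $q^jQ^jD_W=D_{f^{j*}W}$ and $d^jL^jD_W=D_{W'}$, where $W'$ is spanned by the norms of the elements of $W$. Siu's inequality gives $\deg Q^jD_W\le C\deg D_W$. The projection formula gives $\deg P^jD_W=D_W\cdot H_j^{n-1}\le C\deg D_W$. ∎

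The formula for $A_\omega$ gives $A(f_*v)=A(v)+J(v)$, where $J\equiv K_X-f^*K_X$ is Cartier. Therefore
$$A(g^jv)=q^{-j}A(v)+\sum_{i<j}q^{i-j}Q^iJ(v)\le CA(v).\tag{2}$$

A function on $\mathcal V$ is **tame** if, for every $\eta>0$, it is within $\eta A$ of a Cartier b-divisor. It is then continuous on each $\mathcal V_C$. If $\alpha$ is a tame b-divisor, there are arbitrarily high smooth models $Y$ with
$$|\overline{\alpha_Y}-\alpha|\le\eta A.\tag{3}$$
Indeed, take a Cartier $D$ with $|\alpha-D|\le\eta A/2$, and $Y$ carrying $D$ on which $(\alpha-D)_Y$ has simple normal crossing support $\sum E_i$. Then use $\sum A(E_i)\overline{E_i}\le A$.

Call $\chi(v)=\sum a_iv(\mathfrak a_i)$ **basic of size** $\sum a_il_i$ if $a_i\ge0$ and the $\mathfrak a_i$ are nonzero ideals on $X$ with $\mathfrak a_i(l_iH)$ globally generated. An effective divisor $D$ on $X$ is basic of size $\deg D$. Every Cartier $D$ is a difference of basic functions of size $O(\|D\|)$.

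**Lemma 4.** *Consider the basic functions of size at most $c$.*

1. *Their pointwise limits along an ultrafilter are tame.*
2. *Given $v\in\mathcal V_C$ and $\varepsilon>0$, they all satisfy $\chi\ge\chi(v)-\varepsilon$ on a common neighborhood of $v$ in $\mathcal V_C$.*
3. *On a non-empty compact set $M\subset\mathcal V_C$, they are equicontinuous at some point.*

*Proof.* The multiplier ideal $\mathfrak J$ of $\prod\mathfrak a_i^{ma_i}$ satisfies $m\chi-A\le v(\mathfrak J)\le m\chi$ [JM]. By Nadel vanishing, $\mathfrak J(l_mH)$ is globally generated for some $l_m$ depending only on $m$ and $c$ [La, 9.4.26]. So $\chi$ is within $A/m$ of $v(W)/m$ for a subspace $W\subset H^0(l_mH)$, where $v(W)=\min_{s\in W}v(s)$.

(1) The limit of $v(W_i)$ is $v(W)$, where $W$ is the smallest subspace containing $W_i$ for almost all $i$.

(2) Use a basis of $H^0(l_mH)$ that diagonalizes $v$.

(3) The maximum of $\sum v(s_i)$ over the bases $(s_i)$ of $H^0(l_mH)$ is lower semicontinuous in $v$. By Baire's theorem these functions have a common continuity point $v_0\in M$. For $v$ near $v_0$, take a basis diagonalizing both valuations. Together with the argument for (2), this shows that $v-v_0$ is uniformly small on $H^0(l_mH)\setminus\{0\}$. ∎

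**3. An invariant class. –** Write $\operatorname{Lim}$ for the limit of Cesàro means along a fixed non-principal ultrafilter. Write $H_j=\overline{(H_j)_X}-\varphi_j$; the $\varphi_j$ are basic of bounded size. Put $\varphi=\operatorname{Lim}\varphi_j$, choose an $\mathbf R$-divisor $\theta_X$ in the class $\operatorname{Lim}[(H_j)_X]$, and set
$$\theta=\overline{\theta_X}-\varphi .$$

**Lemma 5.** *The b-divisor $\theta$ is tame and big, and $Q\theta\equiv\theta$. For every $\eta>0$, each class close enough to $[\theta_X]$ contains an effective divisor $D$ with $|\overline D-\varphi|\le\eta A$.*

*Proof.* On each smooth model, $[\theta_Y]=\operatorname{Lim}[(H_j)_Y]$. The class of $(Q\alpha)_Y$ depends linearly on that of $\alpha_{Y'}$, for a model $Y'$ containing the images of the divisors of $Y$. The first assertions now follow from Lemmas 3 and 4.

In the proof of Lemma 4(1), we may replace $l_mH$ by $\lceil m\theta_X\rceil+c_0H$, with $c_0$ independent of $m$. An average of many general members of the resulting linear system, divided by $m$, is an effective $D_1$ with $|\overline{D_1}-\varphi|\le\eta A/2$ and class $[\theta_X]+O(1/m)$. Take $D=(1-\delta)D_1+\delta D_2$, where $\delta$ is small and chosen before $m$, and $D_2$ is effective in the required class near the big class $[\theta_X]$. ∎

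For $\alpha$ pseudo-effective and $E$ a prime divisor over $X$, define
$$\operatorname{vol}\alpha=\inf_Y\operatorname{vol}\alpha_Y,\qquad N(\alpha)(E)=\sup_Y\sigma_E(\alpha_Y),\qquad \mu(E)=\inf_Y\operatorname{vol}_{Y|E}(\theta_Y).$$
Here $Y$ runs over smooth models (containing $E$), $\sigma_E$ is Nakayama's asymptotic multiplicity [Na], and $\operatorname{vol}_{Y|E}$ is the restricted volume. All three quantities are monotone in $Y$.

The function $N$ depends only on the numerical class and is subadditive. It vanishes on nef Cartier b-divisors, and $N(G)\le G$ for $G\ge0$. The **envelope** $\operatorname{env}\alpha=\alpha-N(\alpha)$ is monotone in $\alpha$. Pushing effective divisors down to $Y$ gives
$$\operatorname{env}\alpha\le\operatorname{env}\overline{\alpha_Y}\le\overline{\alpha_Y}.\tag{4}$$

If $f(E')=E$ with residual degree $\delta$, then
$$\operatorname{vol}Q\alpha=\operatorname{vol}\alpha,\qquad N(Q\alpha)=QN(\alpha),\qquad \mu(E')=q^{1-n}\delta\,\mu(E).\tag{5}$$
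For divisors on smooth varieties and generically finite morphisms, the first formula is classical and the second is [Na, III.5.16]. In the third, one inequality comes from pulling back Fujita approximations. Equality follows by differentiating the first formula, since $\frac{d}{dt}\operatorname{vol}(D+tE)|_{t=0}=n\operatorname{vol}_{Y|E}(D)$ [BFJ2].

To pass to b-divisors, compare in both directions. If $Y'$ is high with respect to $Y$, then $(Q\alpha)_Y$ is the trace of $Q\overline{\alpha_{Y'}}$. If instead $f:Y\to Y'$ is a morphism, then $(Q\alpha)_Y-f^*\alpha_{Y'}/q$ is exceptional over its Stein factorization.

**4. Inverse branches and charts. –** Choose dense open sets $X_0,X_1\subset X$ such that $f:X_1\to X_0$ is finite étale of degree $d$. For a closed point $x$, set $G_0(x)=\{x\}$ and $G_{j+1}(x)=f^{-1}(G_j(x)\cap X_0)\subset X_1$. The map $f^j$ is regular and étale at the points of $G_j(x)$.

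**Lemma 6.** *There is a dense open set $V\subset X$ with the following property. For every $x\in V$ and $C>0$, there is an $m$ such that no effective $\mathbf R$-divisor of degree at most $C$ has multiplicity at least $q^{-j}$ at all points of $G_j(x)$ for all $j\le m$.*

*Proof.* Pull back by $f^j$ the hyperplane sections through $x$. We obtain an ideal $\mathfrak a_j$ on $X$, generated by sections of $\deg(f^j)H$, and equal to $\mathfrak m_y$ near each $y\in G_j(x)$. By Bézout's inequality, a hypersurface $Z$ contains at most $C_Zq^{(n-1)j}$ points of $G_j(x)$, uniformly in $x$. Hence
$$d^{-j-1}\#G_{j+1}(x)\ge d^{-j}\#G_j(x)-C_0q^{-j}.$$
Fix $j_0$ with $C_0\sum_{j\ge j_0}q^{-j}\le1/2$, and choose $V$ on which $\#G_{j_0}(x)=d^{j_0}$. Then $\#G_j(x)\ge d^j/2$ for all $j$ and all $x\in V$.

Suppose the statement fails for $x$ and $C$. Blow up $\bigcup_{j\le m}G_j(x)$ and set $M_m=(C+2)H-\sum w_yE_y$, where $w_y=\max\{q^{-j}:j\le m,\ y\in G_j(x)\}$. Then $M_m-H$ is big, and the volumes of the $M_m$ form a non-increasing positive sequence.

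Fix $m$. For large divisible $l$, multiplication by a section embeds $H^0(K_X+lH)$ in $H^0(lM_m)$. We can choose this section invertible outside a hypersurface $Z$ that is independent of $l$ and contains the points blown up. For $j\gg m$, the set $G'=G_j(x)\setminus Z$ has at least $d^j/4$ points.

Let $k=\lfloor c\,lq^{-j}\rfloor$, with $c\le1$ a constant such that $k\deg(f^j)<l$. The multiplier ideal of $\mathfrak a_j^k$ is $\mathfrak m_y^{k-n+1}$ near each $y\in G'$. By Nadel vanishing, $H^0(K_X+lH)$ maps onto $\bigoplus_{y\in G'}\mathcal O/\mathfrak m_y^{k-n+1}$. Sections of $lM_j$ have zero image in this sum, so
$$\operatorname{vol}M_j\le\operatorname{vol}M_m-\#G'\,(cq^{-j})^n\le\operatorname{vol}M_m-c^n/4 .$$
As $c$ does not depend on $m$, this is impossible. ∎

An open subset $V'$ of a model $Y_0$ is a **chart** for a big b-divisor $\alpha$ if:

- (C1) on every high smooth model $Y$, we have $\alpha_Y\cdot\Gamma=0$ for all curves $\Gamma$ contracted to a point of $V'$;
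- (C2) there is an ample $\mathbf R$-divisor $B$ on $Y_0$ such that $\alpha-B$ is big and $N(\alpha-B)=0$ over $V'$.

This depends only on the numerical class of $\alpha$.

**Proposition 7.** *Let $\psi\ge0$ be a $Q$-invariant b-divisor vanishing over $V$, and assume that $\alpha=\theta-\psi$ is big. Then $\alpha=\overline{\alpha_X}$ over $V$, and $V$ is a chart for $\alpha$, with $B$ a multiple of $H$.*

*Proof.* Choose $c$ with $\alpha-cH$ big, and then $c'<c$ with $cH-c'(H_j)_X$ ample for all $j$. The function $\phi=\overline{\alpha_X}-\alpha$ equals $\varphi\ge0$ over $V$. For $x\in V$, put
$$\nu(x)=\phi(\operatorname{ord}_x)+N(\alpha-c'H)(\operatorname{ord}_x).$$

Let $y\in G_j(x)$. Since $f^j$ is étale at $y$ and $Q^j\alpha-\alpha$ is pulled back from $X$, we have $\phi(\operatorname{ord}_y)=q^{-j}\phi(\operatorname{ord}_x)$. Moreover $cH-c'H_j$ is the sum of an ample divisor and of $c'\varphi_j$, which vanishes at $\operatorname{ord}_y$. By (5),
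$$N(\alpha-cH)(\operatorname{ord}_y)\ge N(\alpha-c'H_j)(\operatorname{ord}_y)=q^{-j}N(\alpha-c'H)(\operatorname{ord}_x).$$

Suppose $\nu(x)>0$ and fix $m$. On a high model $Y$, take an effective $D\equiv(\alpha-cH)_Y$. Then $\operatorname{mult}_yD_X=\operatorname{ord}_y(D)+\phi(\operatorname{ord}_y)\ge q^{-j}\nu(x)/2$ for all $y\in G_j(x)$, $j\le m$. The degree of $D_X$ does not depend on $m$, which contradicts Lemma 6. So $\nu(x)=0$.

Thus every high model carries effective divisors $D\equiv(\alpha-c'H)_Y$ with $\operatorname{mult}_xD_X$ arbitrarily small. Let $E$ be a divisor of $Y$ whose image in $X$ contains $x$. By (1), $\operatorname{ord}_E(D)+\phi(E)=\operatorname{ord}_E(D_X)$ is arbitrarily small, and both terms are non-negative. So $\phi$ and $N(\alpha-c'H)$ vanish over $V$. ∎

**5. The orbit of the divisors of $V$. –** Let $S$ be the smallest set of prime divisors over $X$ that contains the divisors of $V$ and is stable under images and preimages by $f$.

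**Proposition 8.** *All but finitely many elements of $S$ are divisors of $V$.*

*Proof.* We use three facts.

(a) *For $E\in S$ and $G$ Cartier, $N(\theta+tG)(E)=0$ for small $t>0$.* If $B$ is ample on a model containing $E$, then $N(B+tG)(E)=0$ for small $t$. So (a) holds for the divisors of $V$, by Proposition 7. It passes to images by (5), applied to $QG$. If it holds for $E$, choose an ample $B$ on a model containing $E$ with $N(\theta-B)(E)=0$. Then $N(\theta-QB)$ vanishes at the preimages of $E$, and $QB$ is ample on a model containing them. So (a) passes to preimages.

(b) *We have $\mu(E)\ge c\deg E$ for the divisors of $V$, and $\mu>0$ on $S$.* This follows from (C2) and (5). The last formula of (5) also gives
$$\sum_{f^j(E')=E}\mu(E')\psi(E')=\mu(E)\,P^j\psi(E).\tag{6}$$

(c) *If $D$ is effective on $X$, then $\sum_{E\in S}\mu(E)\operatorname{ord}_E(D)\le C\deg D$.* Indeed, $\operatorname{vol}_{Y|E}(\theta_Y)=\langle\theta_Y^{n-1}\rangle\cdot E$, where $\langle\theta_Y^{n-1}\rangle$ is a movable curve class of bounded $H$-degree [BFJ2]. Consequently every Cartier b-divisor is $\mu$-summable on $S$. So is $\varphi$, because $\varphi_Y\le(\overline{D_X})_Y$ for any effective $D\equiv\theta_Y$.

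**Step 1.–** *If $E\in S$ is not periodic, then $E$ or one of its iterated preimages is a divisor of $V$.*

Suppose not. The sets $f^{-j}(E)$ are disjoint, so (6) and (c) give $P^j\varphi(E)\to0$ and $P^jD(E)\to0$ for every Cartier $D$.

Fix $\varepsilon>0$, and let $G=\overline E$, computed on a smooth model containing $E$. Passing to a higher model lowers $G$ and makes it vanish on any given finite set of other divisors. By (c), we may thus assume $\sum_{E''\in S\setminus\{E\}}\mu(E'')G(E'')\le\varepsilon$.

Write $(Q^jG)_X\le Z_j+D_G$, where $Z_j$ is the part meeting $V$ and $D_G$ is independent of $j$. No divisor of $V$ maps to $E$. Hence (b), (6) and $PQ=\mathrm{id}$ give $\deg Z_j\le C\varepsilon$, with $C$ independent of $G$. By (6) and (c), $\mu(E)P^j\overline{Z_j}(E)\le C\varepsilon$.

Choose $t$ as in (a). At each element of $f^{-j}(E)$ we have $N(\theta+tQ^jG)=0$, so (4) gives
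$$tQ^jG\le\varphi+t\,\overline{(Q^jG)_X}$$
there. Apply $P^j$, evaluate at $E$ and let $j\to\infty$. We get $1=G(E)\le C\varepsilon/\mu(E)$, which is false for small $\varepsilon$.

**Step 2.–** *There is no sequence of distinct $E_j\in S$ with $f^{-1}(E_{j+1})=\{E_j\}$ for all $j\ge0$.*

Otherwise (6) gives $\mu(E_j)\psi(E_j)=\mu(E_0)Q^j\psi(E_0)$. By (c), $Q^jJ(E_0)\to0$, and then $A(g^j\operatorname{ord}_{E_0})\to0$ by (2). But if $D$ is Cartier with $D(E_0)=1$, uniqueness of the preimages and Lemma 3 give
$$1=P^jD(g^j\operatorname{ord}_{E_0})\le CA(g^j\operatorname{ord}_{E_0}).$$

**Step 3.–** Join each $E\in S$ to $f(E)$; this graph is locally finite. Let $S_0$ be the set of vertices that are not divisors of $V$. Only finitely many of them are adjacent to divisors of $V$; call this set $\partial$. Every connected component of $S_0$ meets $\partial$. If $S_0$ is infinite, it contains an infinite injective path, and this path is eventually a backward or a forward orbit $(E_j)$.

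In the backward case, the $E_j$ are eventually non-periodic, and a given divisor is an iterated preimage of only finitely many of them. For large $j$, the preimages of $E_j$ therefore avoid $\partial$ and stay in $S_0$. This contradicts Step 1.

In the forward case, Step 2 provides, for infinitely many $j$, a divisor $E_j'\ne E_j$ mapping to $E_{j+1}$. These divisors are not periodic, and their trees of preimages are disjoint. One of these trees stays in $S_0$, which again contradicts Step 1. ∎

Replace $X$ by a model containing all of $S$, and repeat the constructions with the new $V$ inside the old one. **From now on, every element of $S$ is a divisor on $X$.**

**6. A klt boundary. –** Put $R_N=\sum_{j=1}^NL^jJ$. Then $L^NA=A-R_N$ and $K_X+R_N\equiv L^NK_X$. By Lemma 3, $R_N$ converges to a tame function $R_\infty$. The function $A_\infty=A-R_\infty$ satisfies
$$A_\infty\ge0,\qquad LA_\infty=A_\infty,\qquad |L^NA-A_\infty|\le Cq^{-N}A.\tag{7}$$
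Since $S$ is totally invariant and consists of divisors of $X$, we also have $L^NA(E)\le1$ for $E\in S$.

Let $\Sigma=\{v\in\mathcal V:A_\infty(v)=0\}$. By (7), $g^{-1}(\Sigma)\subset\Sigma$. Since $\Sigma=\{A\le R_\infty\}$ and $A=R_\infty$ on $\Sigma$, the sets $\Sigma\cap\{a\le A\le b\}$ are compact. A **minimal set** is a minimal non-empty compact $g$-invariant subset of some $\mathcal V_C$. The trivial valuation gives the minimal set $\{0\}$.

**Lemma 9.**

1. *For $w\in\Sigma\setminus\{0\}$, there are a constant $C$ and a minimal set $M\subset\Sigma\setminus\{0\}$ each point of which is a limit of iterated $g$-preimages of $w$ lying in $\mathcal V_C$.*
2. *There is a tame $Q$-invariant b-divisor $F\ge0$, vanishing over $V$ and on $S$, such that $\theta-2F$ is big. For every $\varepsilon>0$ there is $\kappa>0$ with $A_\infty+\varepsilon F\ge\kappa A$.*

*Proof.* (1) By (7), the average $P^NA(w)$ of $A$ over $g^{-N}(w)$ is bounded. Choose $v_N\in g^{-N}(w)$ with $A(v_N)$ bounded. By (2), the $g^iv_N$ with $i\le N$ lie in a fixed compact set $\Sigma\cap\{a\le A\le b\}$ with $a>0$. So does the forward orbit of a cluster point of $(v_N)$. The closure of this orbit contains the required minimal set.

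(2) On $\Sigma$ we have $A\le R_N+A/2$ for $N$ large. Hence $A\le D$ on $\Sigma$ for some effective ample divisor $D$ on $X$. Put $F=\operatorname{Lim}Q^jD$. It is tame and $Q$-invariant. With the notation of (1), $F$ is constant on $M\cup\{w\}$ and $F\ge\min_MA>0$ there. So $F>0$ on $\Sigma\setminus\{0\}$.

For $x\in V$, put $\nu(x)=\operatorname{Lim}\operatorname{mult}_x(Q^jD)_X$. The same expression at $y\in G_i(x)$ equals $q^{-i}\nu(x)$, so $\nu(x)=0$ by Lemma 6. Since $Q^jD\le\overline{(Q^jD)_X}$, inequality (1) shows that $F$ vanishes over $V$. It is therefore a b-divisor, and it vanishes on $S$. As $CH-F$ is pseudo-effective, we may rescale $F$ so that $\theta-2F$ is big.

Finally, suppose $A(v_i)=1$ and $(A_\infty+\varepsilon F)(v_i)\to0$. A cluster point $v$ satisfies $R_\infty(v)=1\ge A(v)$ and $F(v)=0$. Then $v\in\Sigma\setminus\{0\}$, a contradiction. ∎

Say that a Cartier b-divisor is **ample on** a model $Y'$ if it is numerically the pull-back of an ample class of $Y'$.

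**Proposition 10.** *Let $\psi$ be a b-divisor with $F/2\le\psi\le F$, and let $\mathcal E\subset\Sigma$ be a finite set of divisorial valuations. There is a Cartier b-divisor $\beta$, ample on some model $Y'$, such that $\beta\ge\operatorname{env}(\theta-\psi)$ everywhere and $\beta\le\theta-\psi$ on $S\cup\mathcal E$.*

*Proof.* Choose $\varepsilon>0$ with $\varepsilon\psi(E)<1/2$ for the prime divisors $E$ of $\mathcal E$, and then $\kappa$ with $A_\infty+\varepsilon\psi\ge\kappa A$. Let $\eta$ be small, and then $N$ large.

Write $L^NK_X=\overline\xi+\chi$, where $\xi$ is the trace on $X$. By Lemma 3, the class of $\xi$ is $O(q^{-N})$ and $|\chi|\le Cq^{-N}A$. By Lemma 5, there is an effective $D\equiv\theta_X-\xi/\varepsilon$ such that $Z=\varepsilon(\overline D-\varphi)-\chi$ satisfies
$$Z\equiv\varepsilon\theta-L^NK_X,\qquad Z_X\ge0,\qquad|Z|\le\eta A.$$

Put $T=R_N+Z-\varepsilon\psi$. Let $Y$ be a log resolution of $(X,T_X)$ containing the divisors of $\mathcal E$, and set $\Delta=T_Y-K_{Y/X}$. Then $\Delta$ has simple normal crossing support and $K_Y+\Delta\equiv\varepsilon(\theta-\psi)_Y$. The coefficient of a divisor $E$ in $\Delta$ is
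$$1-(L^NA-Z+\varepsilon\psi)(E).$$
By (7) and the choice of $\kappa$, it is always less than $1$. It is non-negative on $S$, where $L^NA\le1$, $Z\ge0$ and $\psi=0$. It is non-negative on $\mathcal E$, where $L^NA$ and $Z$ are small.

Write $\Delta=\Delta^+-\Delta^-$. The pair $(Y,\Delta^+)$ is klt, and $K_Y+\Delta^+\equiv\varepsilon(\theta-\psi)_Y+\Delta^-$ is big. By [BCHM, Theorem 1.2], a projective klt pair with big log canonical $\mathbf R$-divisor has a log canonical model. Let $Y'$ be this model. Then
$$\beta=\operatorname{env}\overline{(\theta-\psi)_Y+\Delta^-/\varepsilon}$$
is Cartier and ample on $Y'$. The lower bound follows from (4). The upper bound holds because $\Delta^-$ has no component in $S\cup\mathcal E$. ∎

**7. Proof of Theorem A. –** Set $\alpha=\operatorname{env}(\theta-F)$. By Proposition 7, $\alpha=\theta$ over $V$. Thus $\theta-\alpha$ is a non-negative $Q$-invariant b-divisor vanishing over $V$ and on $S$.

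The b-divisor $\alpha$ is big: if $\theta-F-cH$ is pseudo-effective, then so is $\alpha-cH$, because $N(\theta-F)\le N(\theta-F-cH)$. By Proposition 7 again, $V$ is a chart for $\alpha$.

Proposition 10 provides $\beta\ge\alpha$, ample on a model $Y'$, with $\beta=\alpha$ on $S$. Let $Y'_a$ be the normalization of $Y'$ in the field extension given by $f^a$, so that $f^a:Y'_a\to Y'$ is finite. The b-divisor $\beta_a=\alpha+Q^a(\beta-\alpha)$ is Cartier and ample on $Y'_a$. It satisfies $\beta_a\ge\alpha$, with equality on $S$.

**Lemma 11.** *Let $V'$ be a chart for $\alpha$ whose prime divisors belong to $S$. For every $a\ge0$, we have $\beta_a=\alpha$ over $V'$, and the birational map $V'\dashrightarrow Y'_a$ is an open immersion.*

*Proof.* By (C1), on a high model $\beta_a-\alpha$ is nef over $V'$, and its trace on $V'$ is zero. The negativity lemma gives $\beta_a\le\alpha$ over $V'$, hence equality. Curves contracted to points of $V'$ therefore have $\beta_a$-degree zero, so $V'\to Y'_a$ is a morphism.

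By (C2) and $\beta_a\ge\alpha$, we have $N(\beta_a-B)=0$ over $V'$. If a curve $\Gamma$ on a high model maps onto a curve meeting $V'$, it is thus not contained in the non-nef locus of $\beta_a-B$. Hence $\beta_a\cdot\Gamma\ge B\cdot\Gamma>0$. The morphism is quasi-finite, and Zariski's main theorem concludes. ∎

In particular, $V$ is open in $Y'_a$. Its image $V_a=f^a(V)$ is open in $Y'$, and each valuation centered in $V_a$ is the image under $f^a_*$ of one centered in $V$. So $\beta=\alpha$ over $V_a$, which gives (C1) for $V_a$.

For small $t$, the b-divisor $c'H-t\beta_a$ is the sum of an ample divisor on $X$ and of $t(\overline{(\beta_a)_X}-\beta_a)$. The latter is effective and vanishes over $V$. Hence $N(\alpha-t\beta_a)=0$ over $V$, and by (5), $N(\alpha-t\beta)=0$ over $V_a$. Thus $V_a$ is a chart.

Let $V_{a,b}\subset Y'_b$ be the preimage of $V_a$ under $f^b$. It is a chart for $Q^b\alpha\equiv\alpha$, with ample divisor $tQ^b\beta$, and its prime divisors belong to $S$. By Lemma 11, all the $V_{a,b}$ are open subsets of $Y'$. Their union $U$ is a normal quasi-projective variety.

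Identify these varieties with their sets of local rings in $K$. Since $f(V_a)=V_{a+1}$, we have $V_{a,b}\subset V_{a+1,b+1}$. The normalization of $U$ in the extension given by $f$ is $\bigcup V_{a,b+1}$, and this is $U$ itself. Therefore $f:U\to U$ is a finite morphism. ∎

**8. Recurrent valuations. –** Let $\mathcal G$ be the set of big and nef Cartier b-divisors $\gamma$ such that $\gamma\le\theta$ on $S$. It is stable under $\widetilde Q\gamma=\theta+Q(\gamma-\theta)$, and $\widetilde Q$ preserves volumes.

**Lemma 12.** *Let $\alpha\le\alpha'$ be Cartier, with $\alpha$ big. Let $\gamma\le\alpha'$ be nef and Cartier, with $\gamma-cH$ big and $\deg\gamma\le C$. If $\gamma(u)\ge\alpha(u)+\kappa$ for some $u\in\mathcal V_C$ and $\kappa>0$, then $\operatorname{vol}\alpha'\ge\operatorname{vol}\alpha+\delta$, where $\delta>0$ depends only on $c,C,\kappa$.*

*Proof.* Choose effective divisors $Z_1\sim_{\mathbf Q}\gamma-cH$ and $Z_2\sim_{\mathbf Q}\gamma$ on a high model, with $Z_2(u)<\kappa/2$; this is possible because $\gamma$ is nef and big. By (1), $Z_1(u)\le\overline{(Z_1)_X}(u)$ is bounded. Write $\gamma\sim_{\mathbf Q}(1-t)Z_2+tZ_1+tcH$, with $t$ small and rational.

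For large divisible $l$, we get a copy of $H^0(\lfloor ltc\rfloor H)$ in $H^0(l\gamma)\subset H^0(l\alpha')$. By (1), its nonzero elements $h$ satisfy $u(h)+l\gamma(u)<l\kappa$. So it meets $H^0(l\alpha)$ trivially. ∎

**Lemma 13.** *If $v$ lies in a minimal set, it is the only preimage of $gv$. Every minimal set is contained in $\Sigma$.*

*Proof.* Suppose $gu=gv$ with $u\ne v$. Choose a divisor $H'\sim H$ with $H'(u)>H'(v)$. Choose an effective Cartier $G$ with $QG\ge H'$, for instance $G=qd\,LG_0$ with $G_0\ge H'$ effective. Fix $c>0$ such that $\theta-cG$ is big.

For $\eta>0$, take $Y$ carrying $G$ and satisfying (3) for $\theta$, and an effective $Z\equiv(\theta-cG)_Y$. Put
$$\Psi=cG+\overline Z+\theta-\overline{\theta_Y},\qquad\gamma^*=\theta-Q\Psi+cH'.$$
Then $\Psi\equiv\theta$, and $|\Psi|\le CA$ uniformly in $\eta$ because $\Psi=\overline{\Psi_X}-\varphi$. Also $\Psi\ge cG-\eta A$, and $\Psi\ge cG$ on $S$. So $\gamma^*\equiv cH$ is Cartier, belongs to $\mathcal G$, and satisfies $\gamma^*\le\theta+C\eta A$.

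Since $Q\Psi(u)=Q\Psi(v)$, the values of $\theta-\gamma^*$ at $v$ and $u$ differ by the fixed amount $c(H'(u)-H'(v))>0$. These values are bounded, so they converge along some sequence $\eta\to0$. We obtain $t\in\mathbf R$ and $\kappa>0$ such that, for every $\eta>0$, the set
$$\mathcal N(\eta)=\{\gamma\in\mathcal G:\ \gamma\le\theta+\eta A,\ (\theta-\gamma)(v)>t\}$$
contains some $\gamma^*$ with $(\theta-\gamma^*)(u)<t-\kappa$. Lowering $\gamma^*$ slightly, we may take it to be an ample $\mathbf Q$-divisor on $X$ with class close to $cH$.

Let $s(\eta)$ be the supremum of the volumes in $\mathcal N(\eta)$. It is finite, because $S$ contains almost all divisors of $X$, and it is non-decreasing in $\eta$.

Take $\gamma\in\mathcal N(\eta)$. By recurrence, $(\theta-\gamma)(g^jv)>t$ for some $j\ge1$. By (2), $\gamma'=\widetilde Q^j\gamma$ belongs to $\mathcal N(C\eta)$. Moreover $(\theta-\gamma')(u)>t$, since $g^ju=g^jv$. By Fujita approximation, we may lower $\gamma'$ to a semiample $\mathbf Q$-Cartier b-divisor with almost the same volume. Then $\max(\gamma',\gamma^*)$ is semiample and belongs to $\mathcal N(C\eta)$.

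Lemma 12 now gives $s(C\eta)\ge s(\eta)+\delta$, with $\delta$ independent of $\eta$. Letting $\eta\to0$ gives a contradiction.

Finally, $g$ maps a minimal set $M$ onto itself. For $w\in M$, the unique $N$-th preimage is thus in $M$, and $L^NA(w)=q^{-N}A(g^{-N}w)\to0$. ∎

**Lemma 14.** *Every $v\in\Sigma$ is quasi-monomial. If $v\ne0$ is periodic under $g$, it is interior to a cone of monomial valuations in which all valuations close to $v$ are periodic.*

*Proof.* Quasi-monomial valuations are the same as Abhyankar valuations [JM]. Suppose $v$ is not Abhyankar. There is then a transcendence basis $x_1,\dots,x_n$ of $K$ such that $v$ has the same rational rank and residual transcendence degree as its restriction $v'$ to $K'=\mathbf C(x_1,\dots,x_{n-1})$. Extend $v$ to an algebraic closure of $K$. This field is an immediate extension of the algebraic closure $\overline{K'}$. Hence the supremum $\rho$ of $v(x_n-a)$ over $a\in\overline{K'}$ is not attained.

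Let $\omega'=dx_1\wedge\dots\wedge dx_{n-1}$ and $\omega=\omega'\wedge dx_n$. For $z=x_n-a$, every extension $u$ of $v'$ satisfies
$$A_{\omega'\wedge dz/z}(u)\ge A_{\omega'}(v'),\tag{8}$$
with equality when $u$ is a Gauss extension in the variable $z$. To see this, pass to $K'(a)$ and use log smooth models of the form $Y\times\mathbb P^1$ with boundary $\Delta+\{z=0\}+\{z=\infty\}$. Log canonicity gives the inequality. The equality is clear for monomial $v'$, and follows in general by lower semicontinuity. In particular, $A_{\omega'}(v')+\rho\le A_\omega(v)$, and $\rho$ is finite.

For $s<\rho$, let $D_s$ be the closed disc of radius $e^{-s}$ that contains $v$, in the Berkovich line over the completion of $\overline{K'}$. These discs are nested and have no classical point in common. The field $K\overline{K'}$ defines a curve, mapped to the line by $x_n$. For $s$ close to $\rho$, this cover is unramified over $D_s$. It is then trivial over $D_s$, because the residue characteristic is zero [Be, 6.3.2].

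Let $u_s$ be the valuation of $K$ given by the Gauss point of $D_s$ on the sheet containing $v$. By the equality case of (8),
$$A_\omega(u_s)\le A_\omega(v)-(\rho-s).$$
For $h\in K^*$, the function $s\mapsto u_s(h)$ has slopes bounded by the degree of $h$ on the curve, and it equals $v(h)$ for $s$ close to $\rho$. So each Cartier $D$ satisfies $|D(u_s)-D(v)|\le C\|D\|(\rho-s)$, with $D(u_s)=D(v)$ for $s$ close to $\rho$.

Apply the second property to $\operatorname{div}\omega+R_N$, and the first to the terms of $R_\infty-R_N$. For $N$ large and $s$ close to $\rho$, we get
$$A_\infty(u_s)\le-(1-Cq^{-N})(\rho-s)<0,$$
which contradicts (7).

Now assume $g^Nv=v$, with $n\mid N$ so that $q^N$ is an integer. Write $v=v_{a_0}$, where $v_a$ is monomial with weights $a$ at the generic point of a component of $E_1\cap\dots\cap E_r$. Here $\sum E_i$ is a simple normal crossing divisor on a smooth model $Y$, and the weights $a_0$ are positive and rationally independent.

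Near $a_0$, the numbers $g^Nv_a(E_i)$ and $A_Y(g^Nv_a)$ are linear forms in $a$ with rational coefficients. At $a_0$ they agree with $a_i$ and $\sum a_i$, so they agree identically. The equality $A_Y(u)=\sum u(E_i)$ characterizes the monomial valuations of $(Y,\sum E_i)$ [JM, §5]. By continuity, $g^Nv_a=v_a$ near $a_0$. ∎

**9. Proof of Theorem B. –** Suppose first that some minimal set $M$ is infinite. By Lemmas 13 and 14, it consists of quasi-monomial valuations, and $g^{-1}(M)=M$. By Lemmas 3 and 4(3), there is $v_0\in M$ at which the family $(Q^jD)_{j\ge0}$ is equicontinuous for every Cartier $D$. Every orbit in $M$ enters each neighborhood of $v_0$, so these families are equicontinuous on all of $M$. A minimal equicontinuous system is a translation of a compact abelian group. This gives Assertion (2).

We now assume that all minimal sets are finite, and prove Assertion (1).

**Step 1.–** *If $\gamma\in\mathcal G$ and $\gamma\le\theta-F/2$ on $\Sigma$, then this inequality holds everywhere.*

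Put $\alpha=\theta-F/2$ and $G=\max(\gamma-\alpha,0)$. The b-divisor $G$ is continuous on each $\mathcal V_C$ and vanishes on $S$ and on $\Sigma$. For a smooth model $Y$, (5) gives
$$\operatorname{vol}(\alpha+G)=\operatorname{vol}(\alpha+Q^jG)\le\operatorname{vol}\Big(\alpha_Y+\sum_iG(g^j\operatorname{ord}_{E_i})E_i\Big),$$
where $E_1,\dots,E_k$ are the divisors of $Y$ that are not in $S$.

By (2), the orbit of $(\operatorname{ord}_{E_i})_i$ is relatively compact in some $\mathcal V_C^k$. It accumulates on a minimal set of the product, whose projections are minimal sets and hence lie in $\Sigma$. So all the coefficients tend to zero along a subsequence, and $\operatorname{vol}(\alpha+G)\le\operatorname{vol}\alpha$. Lemma 12, applied to the traces on high models, forces $G=0$.

**Step 2.–** For a finite $g$-invariant set $\mathcal E$ of periodic divisorial valuations, put
$$\mathcal G_{\mathcal E}=\{\gamma\in\mathcal G:\gamma\le\theta-F\text{ on }\mathcal E\},\qquad\psi_{\mathcal E}=\inf\{\theta-\gamma:\gamma\in\mathcal G_{\mathcal E},\ \gamma\le\theta\}.$$
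*We claim that $\psi_{\mathcal E}>F/2$ on $\Sigma\setminus\{0\}$ for some $\mathcal E$.*

Let $\gamma$ occur in the infimum. Being nef and big, it is numerically equivalent to effective divisors $Z\le\eta A$ with $\eta$ arbitrarily small. We have $\theta-\gamma+\varphi=\overline D-Z$, where $D=(\theta-\gamma)_X+Z_X$ is effective and $D\equiv\theta_X$. This has two consequences. By Lemma 4(2), $\psi_{\mathcal E}$ is lower semicontinuous on each $\mathcal V_C$. And $\psi_{\mathcal E}+\varphi$ is concave on each cone of monomial valuations.

Let $v\ne0$ be periodic. By Lemma 14, it is a convex combination of periodic divisorial valuations arbitrarily close to it in such a cone. Let $\mathcal E$ contain their orbits. At these valuations $\psi_{\mathcal E}\ge F$. Concavity, with the continuity of $F$ and $\varphi$, gives $\psi_{\mathcal E}(v)>F(v)/2$.

The family defining $\psi_{\mathcal E}$ is stable under $\widetilde Q$, so $\psi_{\mathcal E}\circ g\ge\psi_{\mathcal E}$. By Lemma 9(1) and semicontinuity, every $w\in\Sigma\setminus\{0\}$ therefore satisfies $\psi_{\mathcal E}(w)>F(w)/2$ for some $\mathcal E$. These conditions are open and $\psi_{\mathcal E}$ increases with $\mathcal E$. The claim follows from the compactness of $\Sigma\cap\{A=1\}$. We fix such an $\mathcal E$.

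**Step 3.–** *Every $\gamma\in\mathcal G_{\mathcal E}$ satisfies $\gamma\le\theta-F/2$.*

By Lemma 9(2), $F\ge c_1A$ on $\Sigma$. By (3), there is $Y$ with $\overline{(\theta-2F)_Y}\le\theta-2F+c_1A$. Subtract from $(\theta-2F)_Y$ an effective divisor numerically equivalent to $(\theta-2F)_Y-cH$. This gives $\gamma_0\in\mathcal G$ with $\gamma_0\le\theta-F$ on $\Sigma$.

Let $\gamma_t=(1-t)\gamma_0+t\gamma\in\mathcal G_{\mathcal E}$. The set of $t\in[0,1]$ such that $\gamma_t\le\theta-F/2$ on $\Sigma$ is closed and contains $0$. For such a $t$, Step 1 gives $\gamma_t\le\theta$ everywhere. By Step 2, the inequality on $\Sigma\cap\{A=1\}$ is then strict. So this set is also open, and it contains $1$. Step 1 concludes.

**Step 4.–** Let $\psi$ be equal to $F$ on the rays of $\mathcal E$ and to $F/2$ elsewhere. Proposition 10 gives $\beta\in\mathcal G_{\mathcal E}$, ample on a model $Y'$. By Step 3, each $\gamma\in\mathcal G_{\mathcal E}$ satisfies $\gamma\le\theta-\psi$, hence $\gamma\le\operatorname{env}(\theta-\psi)\le\beta$.

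In particular, $\widetilde Q\beta\le\beta$. The two sides have the same volume, so they are equal by Lemma 12. Thus $f^*\beta\equiv q\beta$. This class is ample both on $Y'$ and on the normalization of $Y'$ in the extension given by $f$, so these two models coincide. Hence $f$ is a polarized endomorphism of $Y'$. ∎

**10. Proof of Corollary C. –** (1) If $X$ is not uniruled, $K_X$ is pseudo-effective [BDPP]. Let $\gamma$ be the mobile b-divisor of $|l(K_X+\varepsilon H)|$, divided by $l$. Pulling back pluricanonical forms gives $q^j\deg Q^j\gamma\le\deg K_X+C\varepsilon q^j$. On the other hand,
$$\deg Q^j\gamma\ge c\,Q^j\gamma\cdot H_j^{n-1}=c\deg\gamma.$$
So $\deg\gamma\le C\varepsilon$. Letting $l\to\infty$ and $\varepsilon\to0$, we get $K_X\equiv N_0$, where $N_0$ is the negative part of the divisorial Zariski decomposition of $K_X$.

The divisor $(J+f^*N_0)_X$ is effective and numerically equivalent to $K_X$, so it equals $N_0$. By the negativity lemma, $J+f^*N_0=\overline{N_0}$. Hence $A+\overline{N_0}$ is invariant under $f_*$, and $A(g^jv)\to0$ for all $v\in\mathcal V$. The only minimal set is $\{0\}$, so Theorem B gives a polarized model. A non-uniruled normal projective variety with a polarized endomorphism is a finite quotient of an abelian variety, by [NZ] and [GKP, Theorem 1.21].

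(2) Suppose $M$ is as in Theorem B(2). Let $D$ be a Cartier b-divisor vanishing on $S$. By hypothesis, the classes of $Q^{Nm}D$ converge on each smooth model. Let $D_\infty$ be the pointwise limit of $Q^{Nm}D$ along the ultrafilter. Then $Q^ND_\infty-D_\infty$ is tame, numerically trivial and zero on $S$. It is thus pulled back from a divisor supported on $X\setminus V$. On $M$ we have $D_\infty=D\circ\tau$, for a translation $\tau$ independent of $D$. So the functions $(D\circ g^N-D)|_M$ span a finite dimensional space.

By (3), there is a $\mathbf Q$-Cartier b-divisor $D_0\ge0$, close to $F$, that vanishes on $S$ and is positive on $M$. For $h\in K^*$ and $k$ large, $\max(\min(\operatorname{div}h,kD_0),-kD_0)$ vanishes on $S$ and agrees with $\operatorname{div}h$ on $M$. So the functions $v\mapsto g^Nv(h)-v(h)$ on $M$ span a finite dimensional space as well.

But $F$ is a positive constant on $M$, so distinct points of $M$ are inequivalent valuations. By weak approximation, they are linearly independent on $K^*$. Since $M$ is infinite and $g^N$ has no fixed point in $M$, we reach a contradiction. ∎

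## References

[Be] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).

[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).

[BFJ1] S. Boucksom, C. Favre, M. Jonsson, *Degree growth of meromorphic surface maps*, Duke Math. J. 141 (2008).

[BFJ2] S. Boucksom, C. Favre, M. Jonsson, *Differentiability of volumes of divisors and a problem of Teissier*, J. Algebraic Geom. 18 (2009).

[BD] J.-Y. Briend, J. Duval, *Deux caractérisations de la mesure d'équilibre d'un endomorphisme de $\mathrm P^k(\mathbf C)$*, Publ. Math. IHÉS 93 (2001).

[CX] S. Cantat, J. Xie, *Birational conjugacies between endomorphisms on the projective plane*, arXiv:2006.00051.

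[Da] N.-B. Dang, *Degrees of iterates of rational maps on normal projective varieties*, Proc. Lond. Math. Soc. 121 (2020).

[DF] N.-B. Dang, C. Favre, *Spectral interpretations of dynamical degrees and applications*, Ann. of Math. 194 (2021).

[DNT] T.-C. Dinh, V.-A. Nguyên, T. T. Truong, *Equidistribution for meromorphic maps with dominant topological degree*, Indiana Univ. Math. J. 64 (2015).

[Fa] C. Favre, *Les applications monomiales en deux dimensions*, Michigan Math. J. 51 (2003).

[FJ] C. Favre, M. Jonsson, *Dynamical compactifications of $\mathbf C^2$*, Ann. of Math. 173 (2011).

[GKP] D. Greb, S. Kebekus, T. Peternell, *Étale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties*, Duke Math. J. 165 (2016).

[JM] M. Jonsson, M. Mustață, *Valuations and asymptotic invariants for sequences of ideals*, Ann. Inst. Fourier 62 (2012).

[La] R. Lazarsfeld, *Positivity in algebraic geometry I, II*, Springer, 2004.

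[Na] N. Nakayama, *Zariski-decomposition and abundance*, MSJ Memoirs 14, 2004.

[NZ] N. Nakayama, D.-Q. Zhang, *Polarized endomorphisms of complex normal varieties*, Math. Ann. 346 (2010).

[We] A. Weil, *On algebraic groups of transformations*, Amer. J. Math. 77 (1955).

[Yo] S. Yoshikawa, *Construction of log Calabi–Yau boundaries from int-amplified endomorphisms*, arXiv:2610.09437.
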